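# Quantization of holomorphic symplectic log Calabi–Yau varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a $q$-deformation of every smooth affine holomorphic symplectic log Calabi–Yau variety with maximal boundary and rational residues, in any dimension and without a cluster structure. Its defining relations are algebraic functions of $q$ and of finitely many multiplicative periods, which twisting by line bundles shifts by powers of $q$. At roots of unity of large prime order, it has specializations that are finite over their centre. The proof combines a logarithmic symplectic orbifold compactification with a local Torelli theorem for its noncommutative deformations.

## 0. Introduction

### 0.1. Overview

Argüz and Bousseau [AB] identified Donaldson–Thomas (DT) invariants of quivers with potential having trivial attractor invariants with counts of rational curves in holomorphic symplectic cluster varieties. DT invariants have a refinement depending on a parameter $q$. The refined invariants govern quantum cluster varieties [BZ, FG, DM], which are noncommutative deformations defined algebraically in $q$.

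The relation between DT invariants and curves is expected to hold for holomorphic symplectic varieties well beyond the cluster case [KS], [AB, §0.1]. This suggests that $q$-deformations come from the geometry and do not need a quiver. Deformation quantization, however, only gives power series in $\hbar$. It gives no reason for the result to be algebraic in $e^\hbar$, and it cannot be evaluated at a root of unity.

We show that algebraic $q$-deformations exist for the whole class of smooth affine symplectic log Calabi–Yau varieties with maximal boundary. Such a variety need not contain a torus.

### 0.2. Background and main result

#### 0.2.1. Symplectic log Calabi–Yau varieties

Throughout, $U$ is a smooth connected affine complex variety of dimension $2n>0$ with an algebraic symplectic form $\sigma$. For a simple normal crossing (snc) compactification $(X_0,D_0)$, we assume:

- $\sigma$ has at most logarithmic poles, and $K_{X_0}+D_0$ has Kodaira dimension zero;
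- $\sigma^n$ has non-zero residue at some zero-dimensional stratum (*maximal boundary*);
- the residues of $\sigma$ along the codimension two strata, which are constants, are rational.

These conditions do not depend on the compactification. We rescale $\sigma$ so that the matrix $\pi$ of §1.3, which is inverse to a matrix of residues, is integral. We denote by $\rho$ the rank of $\operatorname{Pic}(U)$.

#### 0.2.2. Noncommutative deformations

In Theorem 1.1 we construct an snc orbifold compactification $(\mathcal X,D)$ of $U$ on which $\sigma$ is everywhere non-degenerate as a logarithmic form. A *$q$-deformation* is a noncommutative deformation of its structure sheaf with two properties. The components of $D$ remain two-sided ideals, and at a zero-dimensional stratum their equations satisfy $x_ix_j=q^{\pi_{ij}}x_jx_i$ to leading order (Definition 2.2).

A line bundle $L$ deforms to a module over a $q$-deformation. The endomorphisms of this module form a new $q$-deformation, the *twist* by $L$.

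#### 0.2.3. Main result

**Theorem 0.1.** *There exist a smooth connected affine variety $S$, a point $y_0\in S$, an étale morphism*
$$(q,t_1,\dots,t_\rho):S\longrightarrow(\mathbb C^*)^{1+\rho},\qquad q(y_0)=1,$$
*and a finitely presented $\mathcal O(S)$-algebra $\mathbf A$ with the following properties.*

1. *Over the local ring of $y_0$, the algebra $\mathbf A$ is flat, and commutative modulo $q-1$. Its fibre at $y_0$ is $\mathcal O(U)$, and $[f,g]/(q-1)$ induces the Poisson bracket of $\sigma$.*
2. *On the formal neighbourhood of $y_0$, it is the algebra of functions on $U$ of the universal $q$-deformation of $(\mathcal X,D)$.*
3. *Twisting by $L$ acts on $q$-deformations by*
$$(q,t_1,\dots,t_\rho)\longmapsto(q,\ q^{L\cdot\beta_1}t_1,\dots,q^{L\cdot\beta_\rho}t_\rho),$$
*where $\beta_1,\dots,\beta_\rho$ is a basis of the dual of $\operatorname{Pic}(U)\otimes\mathbb Q$.*
4. *If $\rho=0$, the substitution $q=e^\hbar$ gives the Fedosov quantization of §2.3. This quantization is therefore defined by finitely many relations whose coefficients are algebraic functions of $e^\hbar$.*

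For any $\rho$, the curve on which the $t_j$ are constant gives a one-parameter quantization of $U$ that is algebraic in $q$. Algebraicity also lets us specialize $q$, and we obtain a quantum Frobenius map.

**Theorem 0.2.** *For every sufficiently large prime $\ell$, there are points $y\in S$ such that $q(y)$ has order $\ell$ and $\mathbf A_y$ is a domain, finite of rank $\ell^{2n}$ over its centre. As $\ell$ varies, these points are Zariski dense in $S$.*

In particular, a general central character of such an $\mathbf A_y$ belongs to a unique irreducible representation, which has dimension $\ell^n$.

The periods $t_j$ are read off from the one-dimensional strata of $D$, which stay commutative in every deformation. We compute their behaviour under twisting by K-theory on the two-dimensional strata. Hodge theory then shows that there are enough periods to give a coordinate system.

These results fall short of a refined DT/GW correspondence for general $U$. We give no enumerative formula for the structure constants and no quantum theta basis. The family is constructed only étale locally on the torus, and Theorem 0.2 does not cover every point of $S$ lying over a root of unity. For $\rho>0$, we do not compare $\log t_j$ with the de Rham periods of a quantization.

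### 0.3. Related works

**Cluster varieties and surfaces.** Quantum cluster varieties are due to Berenstein–Zelevinsky [BZ] and Fock–Goncharov [FG]. Their relation with refined DT invariants is developed in [DM]. In dimension two, more precise results than ours follow from the work of Van den Bergh [VdB] and Rains [Ra], and from Bousseau's construction by higher genus curve counts [Bo]. The idea of restricting the Grothendieck group to a commutative boundary curve comes from this theory of noncommutative surfaces. Our periods are modelled on those of Gross–Hacking–Keel [GHK] and Ruddat–Siebert [RS].

**Deformation quantization and Hodge theory.** Kontsevich [Ko] obtained finitely presented quantizations over $\mathbb C[[\hbar]]$ from suitable Poisson compactifications. The expectation that quantizations are governed by exponentiated periods goes back to him and to [KKP]. Lindberg–Pym [LP] develop it and establish it for toric Poisson varieties. Theorem 0.1 is a statement of this kind, and a multiplicative analogue of Losev's description of quantizations of conical symplectic singularities [Los]. The argument of §2.3 is that of Fedosov [Fe] and Nest–Tsygan [NT]. Lemma 1.2(3) is an orbifold form of part of a theorem of Harder [Ha].

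**Roots of unity.** Large centres are known for quantum cluster varieties [FG], skein algebras [FKL] and quantum character varieties [GJS], using the explicit structure of these algebras. Our proof instead follows the Frobenius-constant quantizations of Bezrukavnikov–Kaledin [BK], in mixed characteristic.

## 1. Logarithmic symplectic compactifications

### 1.1. Existence

A *stratum* of an snc pair is the total space or a component of an intersection of boundary divisors.

**Theorem 1.1.** *There are a smooth proper Deligne–Mumford stack $\mathcal X$, with projective coarse space $X$, and an snc divisor $D=D_1+\dots+D_r$ with complement $U$, such that:*

- (a) *$\sigma$ is a non-degenerate section of $\Omega^2_{\mathcal X}(\log D)$.*
- (b) *There is an ample Cartier divisor $H=\sum a_iD_i$ on $X$ with all $a_i>0$.*
- (c) *Every non-empty intersection of the $D_i$ is connected and contains a zero-dimensional stratum.*
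- (d) *Stabilizers act faithfully on $\bigoplus\mathcal O(D_i)$. The locus $X^\circ$ of points with trivial stabilizer contains the strata of dimension at most one, and its complement has codimension at least three. The orbifold points of the two-dimensional strata are of type $A$.*

*Proof.* **Step 1: a dlt model.** Resolving a projective closure of $U$ gives an snc compactification $(X_0,D_0)$ and an ample $\mathbb R$-divisor $H_0$ with support $D_0$. We take the coefficients of $H_0$ positive and linearly independent over $\mathbb Q$. Let $F\sim K_{X_0}+D_0$ be the zero divisor of the logarithmic form $\sigma^n$. It is supported on $D_0$.

By moving a small multiple of $H_0$, we see that $D_0$ is $\mathbb R$-linearly equivalent to a big klt boundary. By [BCHM], the $(K_{X_0}+D_0)$-MMP with scaling of $H_0$ ends with a $\mathbb Q$-factorial dlt pair $(X',D')$ such that $K_{X'}+D'$ is semiample. The Kodaira dimension is zero, so $F$ has been contracted and $K_{X'}+D'\sim0$.

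The program is an isomorphism outside $F$. Hence a zero-dimensional stratum survives and $U\subset X'$. As $U$ is affine, its complement is $D'$. The minimal lc centres of a dlt Calabi–Yau pair all have the same dimension [Kol, Thm 4.40], so every lc centre contains a zero-dimensional one.

The transform $H'$ of $H_0$ is nef and big. Thus $X'$ is of Fano type, its nef cone is rational polyhedral, and $H'$ defines a birational contraction $f:X'\to X$. By the choice of coefficients, a contracted curve has degree zero on every component of $D'$. Small rational perturbations of the coefficients of $H'$ therefore define the same contraction. So the boundary components $D_i$ of $X$ are $\mathbb Q$-Cartier and (b) holds.

A contracted curve is either contained in or disjoint from each boundary component. It therefore meets neither $U$ nor any zero-dimensional lc centre. Hence $f$ is an isomorphism over $U$ and at the generic point of every lc centre, and $(X,D)$ is dlt.

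**Step 2: smoothness.** Set
$$\mathcal X=\Big[\operatorname{Spec}_X\bigoplus_{E\in\mathbb Z^r}\mathcal O_X(E)\ \Big/\ \mathbb G_m^r\Big].$$
Locally, $\mathcal X$ is a finite abelian quotient of a normal variety $V$ on which the $D_i$ are Cartier. The map $V\to X$ is finite, and étale wherever the $D_i$ are Cartier. So $V$ with its boundary is dlt. In particular $V$ is Cohen–Macaulay, and it is smooth over $U$.

Let $x\in V$, and let $x_1,\dots,x_k$ be equations of the $D_i$ through $x$. The ideal $I=(x_1,\dots,x_k)$ cuts out the minimal lc centre $W$ through $x$. It does so scheme-theoretically, because the $x_i$ form a regular sequence and the quotient is generically reduced. By adjunction, $W$ is normal and klt at $x$. The pair is snc along the smooth locus $W^{\rm sm}$.

Along $W^{\rm sm}$, let $\epsilon=\sum x_i\partial_{x_i}$. Its Lie derivative vanishes on logarithmic forms modulo $I$, so $\iota_\epsilon\sigma$ is closed modulo $I$. Thus
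$$\iota_\epsilon\sigma\equiv\sum c_i\,d\log x_i+\alpha,$$
with constants $c_i$ and a closed one-form $\alpha$ on $W^{\rm sm}$. The form $\alpha$ extends to a resolution of $W$ by [GKKP]. Since $W$ has rational singularities, $\alpha=dh$ analytically near $x$.

Lift $h$ to $V$, and define $\xi$ by $\iota_\xi\sigma=\sum c_i\,d\log x_i+dh$. This is a logarithmic vector field on the snc locus. By normality, it is a derivation of $\mathcal O_V$ preserving each ideal $(x_i)$. It agrees with $\epsilon$ along $W^{\rm sm}$, so
$$\xi(\mathcal O_V)\subset I,\qquad \xi(x_i)\in x_i(1+I).$$
Hence $\xi$ acts on $I^m/I^{m+1}$ as multiplication by $m$. Its eigenspaces split the $I$-adic filtration and give an isomorphism
$$\widehat{\mathcal O}_{V,x}\simeq\widehat{\mathcal O}_{W,x}[[x_1,\dots,x_k]]$$
preserving the ideals $(x_i)$. If $W$ were singular at $x$, this ring would be singular at a prime containing none of the $x_i$. This contradicts the smoothness of $V$ over $U$. So $W$ and $V$ are smooth, the boundary is snc, and (a) follows.

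**Step 3: the remaining properties.** Blow up all proper strata, in order of increasing dimension. This preserves (a), (b) and the faithfulness in (d), and it gives (c). Zero-dimensional strata still have trivial stabilizer, and hence so does the generic point of every stratum.

Let $g\ne1$ fix an interior point of a stratum $W$. It acts non-trivially on the normal space, by faithfulness. It also acts non-trivially on the tangent space of $W$, with determinant one because it preserves the residue of $\sigma^n$. So $g$ has at least two non-trivial eigenvalues along $W$, and at least three in total. This proves (d). ∎

### 1.2. Cohomology of strata

Put $\mathcal E=\Omega^1_{\mathcal X}(\log D)$ and $\mathcal T=\mathcal E^\vee$. The form $\sigma$ identifies these two bundles. A stratum $W$ of codimension $k$, with boundary $D_W$, satisfies $K_W\simeq\mathcal O_W(-D_W)$, and there is an exact sequence
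$$0\to\Omega^1_W(\log D_W)\to\mathcal E|_W\to\mathcal O_W^k\to0.\tag{1.1}$$

Each one-dimensional stratum is a $\mathbb P^1$ with two zero-dimensional strata. Let $Z$ be the union of these curves. Let $\Gamma$ be the graph whose vertices and edges are the strata of dimension zero and one.

The letter $Y$ always denotes a two-dimensional stratum. The ideal $\mathcal I_Z$ surjects onto $\bigoplus_YK_Y$, and the kernel is an iterated extension of the sheaves $K_W$ with $\dim W\ge3$. We call this the *filtration by strata*.

**Lemma 1.2.**

1. *For every stratum, $H^j(W,\mathcal O_W)=0$ for $j>0$. The surfaces $Y$ are rational, and $H^1(\mathcal X,\mathcal E)=\operatorname{Pic}(U)\otimes\mathbb C$.*
2. *The one-dimensional strata contained in a given stratum of positive dimension form a connected graph. The boundary cycles $\partial Y$ span $H_1(\Gamma,\mathbb Q)$.*
3. *For every stratum, $H^j(W,\mathcal E|_W)=0$ for $j\ge2$.*
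4. *A global section of $\mathcal E^{\otimes2}$ that vanishes at one vertex of $\Gamma$ is zero.*

*Proof.* (1) A log Calabi–Yau pair with a zero-dimensional lc centre is rationally connected [KX]. This gives the first two claims. The last one follows from the residue sequence, since $H^1(\Omega^1_{\mathcal X})=\operatorname{Pic}(X)\otimes\mathbb C$.

(2) By (1) and Serre duality, $H^j(K_W)=0$ for $j<\dim W$. The filtration by strata gives $H^1(\mathcal I_Z)=0$, so $Z$ is connected. The same argument applies inside any stratum. It also gives an injection
$$H^1(\Gamma,\mathbb C)=H^1(\mathcal O_Z)=H^2(\mathcal I_Z)\hookrightarrow\bigoplus_YH^2(K_Y)=\bigoplus_YH^1(\partial Y,\mathbb C).$$

(3) Let $\overline N\to W$ be the fibre product of the bundles $\mathbb P(\mathcal O\oplus\mathcal O(D_i))$ for $D_i\supset W$. Let $N\subset\overline N$ be the torus bundle over $W\setminus D_W$. The logarithmic cotangent bundle of $\overline N$ is the pullback of $\mathcal E|_W$. Hence
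$$\operatorname{Gr}_F^aH^{a+j}(N)=H^j(W,\wedge^a\mathcal E).$$

Use Deligne's splitting $I^{a,b}$ of the mixed Hodge structure [PS], which is compatible with cup product. We have $H^2(\mathcal O_{\overline N})=0$, and the boundary divisors of $\overline N$ have no $H^1$. Hence $[\sigma]\in I^{2,2}$.

Multiplication by $\sigma^{n-1}$ is an isomorphism $\mathcal E\to\wedge^{2n-1}\mathcal E$. So it maps $I^{1,b}\subset H^{j+1}(N)$ injectively to $I^{2n-1,b+2n-2}\subset H^{j+2n-1}(N)$. Only the indices $b\ge j$ occur, because $N$ is smooth. For $j\ge2$, Hodge symmetry bounds the dimension of the target by that of
$$F^{2n}H^{j+2n-1}(N)=H^{j-1}(W,\mathcal O_W)=0.$$

(4) The bundle $\Omega^1_W(\log D_W)$ has degree zero and is generically semipositive [CP], hence semistable. By (1.1), the same holds for $\mathcal E^{\otimes2}|_W$. So $H^0(\mathcal E^{\otimes2}\otimes K_W)=0$ when $\dim W>0$, and a section vanishing on $Z$ is zero. Finally, $Z$ is connected, and $\mathcal E$ is trivial on each of its components by (1.1). ∎

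### 1.3. Detecting line bundles on surfaces

For a vertex $p$, let $M_p$ be the lattice with basis $m_i=d\log x_i$, indexed by the divisors $D_i$ through $p$. The Poisson bivector gives a non-degenerate skew form $\pi$ on $M_p$.

Let $C$ be an edge oriented from $p$ to $p'$, and let $\bar C$ be the opposite edge. Write $m_C\in M_p$ for the basis vector of the divisor transverse to $C$ at $p$. The trivialization of $\mathcal E|_C$ identifies $(M_p,\pi)$ with $(M_{p'},\pi)$ by
$$m_{\bar C}=-m_C,\qquad m_i'=m_i-(D_i\cdot C)\,m_C\quad\text{for }D_i\supset C.\tag{1.2}$$
Our normalization of $\sigma$ is that $\pi$ is integral at one vertex, and hence at all of them.

Orient each cycle $\partial Y$. Let $C$ be an edge of this cycle, from $p$ to $p'$. Let $C^-$ and $C^+$ be the adjacent edges, oriented away from $p$ and $p'$ respectively. Then $m_{C^+}=m_{C^-}-(C^2)_Y\,m_C$. It follows that the integer
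$$\pi_Y=\pi(m_C,m_{C^-})$$
does not depend on $C$. It vanishes exactly when the Poisson structure of $Y$ vanishes.

**Proposition 1.3.** *Let $L\in\operatorname{Pic}(X)\otimes\mathbb Q$. Suppose that there are rational numbers $b_C=-b_{\bar C}$ such that*
$$\pi_Y\,(G\cdot L\cdot Y)=\sum_{C\in\partial Y}b_C\,(G\cdot C)$$
*for all $Y$ and all $G\in\operatorname{Pic}(X)$. Then $L$ is a linear combination of the $D_i$.*

*Proof.* The class $\pi_YL|_Y-\sum b_CC$ is restricted from $X$, and it is orthogonal to all classes restricted from $X$. By the Hodge index theorem,
$$\pi_YL|_Y=\sum_{C\in\partial Y}b_C\,C.\tag{1.3}$$

Define $e_p\in M_p\otimes\mathbb Q$ by $\pi(m_C,e_p)=b_C$ for all edges $C$ leaving $p$. Then $\pi(m_C,e_p-e_{p'})=0$. Intersecting (1.3) with $C$ gives, for every $Y\supset C$,
$$\pi(m_{C^-},e_p-e_{p'})=b_{C^-}-b_{C^+}-(C^2)_Y\,b_C=-\pi_Y\,(L\cdot C).$$
Therefore $e_p-e_{p'}=(L\cdot C)\,m_C$. By Lemma 1.2(2), the coefficient of $m_i$ in $e_p$ does not depend on the vertex $p\in D_i$. These coefficients define a boundary $\mathbb Q$-divisor $E$, and (1.2) gives $E\cdot C=L\cdot C$ for all $C$.

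Suppose that $\pi_Y\ne0$. Orthogonal projection splits (1.1). It turns the tautological logarithmic connection on $\mathcal O(-E)$ into a logarithmic connection on $\mathcal O(-E)|_Y$, whose residue along $C$ is $\pi(m_C,e_p)/\pi_Y=b_C/\pi_Y$. The residue formula for the first Chern class and (1.3) give $E|_Y=L|_Y$.

Put $L'=L-E$. It has degree zero on all edges, so $c_1(L')$ lifts to $H^1$ of
$$\ker\Big(\Omega^1_{\mathcal X}\to\bigoplus_C\Omega^1_C\Big)\subset\mathcal I_Z\mathcal E.$$
Let $\alpha\in H^1(\mathcal I_Z\mathcal E)$ be the resulting class. By Lemma 1.2(1), it suffices to prove that $\alpha=0$.

Serre duality and Lemma 1.2(3) give $H^1(\mathcal E\otimes K_W)=0$ for $\dim W\ge3$. So $\alpha$ is determined by its images $\alpha_Y\in H^1(\mathcal E\otimes K_Y)$. Each $\alpha_Y$ comes from the class of $L'|_Y$ in
$$H^1\big(\Omega^1_Y(\log D_Y)(-D_Y)\big)\subset H^1(\Omega^1_Y).$$
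If $\pi_Y\ne0$, this class is zero. If $\pi_Y=0$, consider the map
$$H^1(\mathcal E\otimes K_Y)\simeq H^1(\mathcal T\otimes K_Y)\to H^1\big(T_Y(-\log D_Y)\otimes K_Y\big).$$
It is injective, because $H^1(K_Y)=0$. It kills $\alpha_Y$, because the Poisson structure of $Y$ vanishes. So $\alpha_Y=0$ in both cases. ∎

## 2. Noncommutative deformations

### 2.1. The parameter $q$

Let $(B,\mathfrak m)$ be an Artinian local $\mathbb C$-algebra. A *deformation* over $B$ consists of:

- a sheaf $\mathcal A$ of flat associative $B$-algebras on $X^\circ$;
- two-sided ideals $\mathcal J_i$ with flat quotients;
- an identification of their reductions with $\mathcal O$ and $\mathcal O(-D_i)$.

By Nakayama's lemma, a lift $x_i\in\mathcal J_i$ of a local equation generates $\mathcal J_i$ on either side. By flatness, $\mathcal J_i\mathcal J_j=\mathcal J_i\cap\mathcal J_j$ for $i\neq j$. So every boundary divisor $E=\sum E_iD_i$ defines an invertible fractional ideal $\mathcal A(E)=\prod\mathcal J_i^{-E_i}$.

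At a vertex $p$, we have $\mathcal A/\sum_{D_i\ni p}\mathcal J_i=B$. The images in $B$ of the commutators $x_ix_jx_i^{-1}x_j^{-1}$ define an alternating bicharacter $\chi_p:M_p\times M_p\to B^*$. It does not depend on the generators.

For an edge $C$, the quotient $\mathcal A/\sum_{D_i\supset C}\mathcal J_i$ is a flat deformation of $\mathcal O_{\mathbb P^1}$. It is commutative, since on each standard chart it is generated by one element. So it defines a curve $C_B\simeq\mathbb P^1_B$, with a coordinate $z$ for which the two vertices are $0$ and $\infty$.

**Lemma 2.1.** *The identification (1.2) carries $\chi_p$ to $\chi_{p'}$.*

*Proof.* For $D_i\supset C$, the bimodule $\mathcal J_i|_C$ is a line bundle twisted by an automorphism $z\mapsto\mu_iz$. Choose a rational section $x_i$ of it whose divisor is a multiple of $p'$. Then $x_ix_j$ and $x_jx_i$ are sections of $\mathcal J_i\mathcal J_j|_C$ with the same divisor. So $z$ and the $x_i$ commute with each other up to constants, and these constants give $\chi_p$. The generators at $p'$ are $z^{-1}$ and $x_iz^{-D_i\cdot C}$, as in (1.2). ∎

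**Definition 2.2.** A *$q$-deformation* is a deformation together with an element $q\in1+\mathfrak m$ such that $\chi_p=q^{\pi}$ at one vertex, and hence at all vertices. We denote by $\mathrm{Def}$ the functor of isomorphism classes of $q$-deformations.

**Lemma 2.3.** *A $q$-deformation with $q=1$ is commutative. To first order, the commutator of a $q$-deformation is $q-1$ times the Poisson bracket. The functor $\mathrm{Def}$ has a hull, whose tangent space has dimension at most $1+\rho$.*

*Proof.* Suppose that $\mathcal A$ is commutative modulo an ideal of length one. The commutator is then a bivector tangent to each $D_i$, so it is a section of $\wedge^2\mathcal T$. It extends from $X^\circ$ to $\mathcal X$, and its value at $p$ is $\chi_p-1$. Lemma 1.2(4) and induction on the length of $B$ give the first two claims.

Commutative first order deformations are classified by $H^1(X^\circ,\mathcal T)$. This equals $H^1(\mathcal X,\mathcal T)$ by Theorem 1.1(d), and so it has dimension $\rho$. Flat algebras and their ideals glue along fibre products of Artinian rings, so Schlessinger's criterion [Sc] gives a hull. ∎

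Let $\iota:X^\circ\to X$ be the inclusion. By Theorem 1.1(d), $R^1\iota_*\mathcal O(E)=0$. Hence $\iota_*\mathcal A(E)$ is a flat deformation of $\mathcal O_X(E)$.

Since $H^1(\mathcal O_X)=H^2(\mathcal O_X)=0$, every $G\in\operatorname{Pic}(X)$ lifts to a locally free right $\iota_*\mathcal A$-module $\mathcal A(G)$, uniquely up to isomorphism. The *twist* by $L\in\operatorname{Pic}(X)$ is
$$\tau_L\mathcal A=\mathcal End(\mathcal A(L)),$$
with the induced ideals. It is locally isomorphic to $\mathcal A$, so it is a $q$-deformation with the same $q$. If $L$ is a boundary divisor, then $\tau_L\mathcal A\simeq\mathcal A$.

### 2.2. Homogeneous coordinate rings

Set
$$R=\bigoplus_{k\ge0}H^0(X,kH),\qquad I_i=\bigoplus_{k\ge0}H^0(X,kH-D_i).$$
Let $s\in R_1$ be the section $1$, so that $\mathcal O(U)=R/(s-1)$. We replace $H$ by a multiple so that the following hold [ERT]:

- the corresponding groups $H^1$ vanish;
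- the ideals $I_i$ are generated in degree one;
- the algebras $R$ and $R/I_i$ are Koszul.

A *graded model* over a Noetherian local ring $B$ is a deformation $(\mathcal R,s,\mathcal I_i)$ of $(R,s,I_i)$ of the following kind. The algebra $\mathcal R$ is associative, $s$ is central, and the $\mathcal I_i$ are two-sided ideals. The algebras $\mathcal R$ and $\mathcal R/\mathcal I_i$ are free of finite rank in each degree. Finally, with the factors taken in any order,
$$\mathcal I_1^{a_1}\cdots\mathcal I_r^{a_r}\subset s\mathcal R.\tag{2.1}$$
By Nakayama's lemma, $\mathcal R$ is quadratic and the $\mathcal I_i$ are generated in degree one.

**Lemma 2.4.**

1. *For quadratic algebras deforming $R$ or $R/I_i$, freeness in degrees at most three implies freeness in all degrees.*
2. *Over an Artinian ring, graded models are equivalent to deformations.*
3. *The values of $\chi_p$ are regular functions of finitely many structure constants of the graded model.*

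*Proof.* (1) This is the Koszul deformation principle [PP], whose proof we recall. Let $V$ and $Q\subset V^{\otimes2}$ be the generators and relations, and put $K=(V\otimes Q)\cap(Q\otimes V)$. Freeness in degree three shows that $K$ is free and commutes with reduction. By induction on $k$, the complex
$$\mathcal R_{k-3}\otimes K\to\mathcal R_{k-2}\otimes Q\to\mathcal R_{k-1}\otimes V$$
consists of free modules. Its reduction is exact in the middle, so its cokernel $\mathcal R_k$ is free.

(2) A deformation gives the graded model $\mathcal R_k=H^0(X^\circ,\mathcal A(kH))$, with the analogous ideals. These modules are free by the vanishing of $H^1$.

Conversely, commutators are nilpotent in a graded model. So it can be Ore localized at any $f\in\mathcal R_1$. The degree zero parts of these localizations glue to a sheaf $\mathcal A$ with ideals $\mathcal J_i$. By (2.1) and Nakayama's lemma, $sf^{-1}$ generates $\mathcal A(-H)$ on $X^\circ$. Division by $s^k$ therefore maps $\mathcal R_k$ to $H^0(\mathcal A(kH))$. This map is an isomorphism because its reduction is one.

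(3) Choose $f\in\mathcal R_1$ generating $\mathcal A(H)$ at $p$, and $g_i\in(\mathcal I_i)_1$ generating $\mathcal A(H-D_i)$ at $p$. Any ordering of the product $f\prod g_i^{a_i}$ is divisible by $s$, and the quotient does not vanish at $p$. Exchanging two adjacent factors multiplies the value of the quotient at $p$ by $\chi_p$ of their exponents. These exponents generate $M_p$. ∎

We use (3) to define $\chi_p$ for graded models over any local ring.

### 2.3. The Fedosov quantization

**Proposition 2.5.** *There is a graded model over $\mathbb C[[\hbar]]$ with $\chi_p=e^{\hbar\pi}$.*

*Proof.* Let $\mathcal W=\widehat{\operatorname{Sym}}(\mathcal E)[[\hbar]]$, with the fibrewise Moyal product. Give $\mathcal E$ degree one and $\hbar$ degree two. We use $C^\infty$ forms on $\mathcal X$ whose holomorphic part is logarithmic.

On forms with values in $\mathcal W$, let $\delta$ be the Koszul differential. It has type $(1,0)$ and degree $-1$. Its cohomology consists of the scalar forms of type $(0,\bullet)$.

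By Moser's argument, there are coordinates near $p$ in which $\sigma$ has constant coefficients in the $d\log x_i$. Using a partition of unity, choose a torsion-free symplectic logarithmic connection $\nabla$ with $(0,1)$-part $\bar\partial$ that is trivial in these coordinates. View its curvature $\Theta$ as a form with values in $\hbar^{-1}\operatorname{Sym}^2\mathcal E$.

For a one-form $u$ of positive degree with values in $\hbar^{-1}\mathcal W$, set
$$\mathcal D=-\delta+\nabla+[u,-],\qquad F=\Theta-\delta u+\nabla u+\tfrac12[u,u].$$
Then $\mathcal D^2=[F,-]$ and $\mathcal DF=0$. We solve $F=0$ degree by degree, starting from $u=0$.

Let $F_k$ be the lowest term of $F$, and let $f$ be its scalar $(0,2)$-part, which is zero for $k=0$. The identity $\mathcal DF=0$ gives $\delta F_k=0$ and $\bar\partial f=0$. As $H^2(\mathcal O_X)=0$, we can write $f=\bar\partial b$. Replacing $u$ by $u-b$ changes $F$ by $-db$ and removes $f$. Now $F_k=\delta u_{k+1}$ for some $u_{k+1}$, and adding $u_{k+1}$ to $u$ removes $F_k$.

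We can make all these corrections vanish on a fixed polydisc around $p$. Indeed, $b$ is $\bar\partial$-closed where $f$ vanishes, so we may subtract $\bar\partial$ of a cut-off primitive. This shrinks the polydisc by an arbitrarily small amount at each step.

For a boundary divisor $E$, let $\mathcal F(E)$ be the module of global $\mathcal D$-flat sections of $\mathcal O(E)\otimes\mathcal W$. Modulo $\hbar$, filter the complex defined by $\mathcal D$ by symmetric degree plus holomorphic form degree. The positive graded pieces are acyclic, and the zeroth one is the Dolbeault complex of $\mathcal O(E)$. So whenever $H^1(\mathcal O(E))=0$, the module $\mathcal F(E)$ is free over $\mathbb C[[\hbar]]$, with reduction $H^0(\mathcal O(E))$.

The modules $\mathcal F(kH)$ and $\mathcal F(kH-D_i)$ form a graded model. Near $p$, flat sections are identified with Laurent series, and their product is $x^m*x^{m'}=e^{\hbar\pi(m,m')/2}x^{m+m'}$. Hence $\chi_p=e^{\hbar\pi}$. ∎

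We call $\bigcup_k\mathcal F(kH)$ the *Fedosov quantization* of $U$.

## 3. Quantum periods

### 3.1. Definition

Consider a $q$-deformation over $B$, and glue the curves $C_B$ into a commutative curve $Z_B$. Let $\mathcal N$ be a line bundle on $Z_B$, with chosen bases at the vertices.

Suppose that $\mathcal N$ has degree $d$ on an oriented edge $C$. The coordinate $z$ identifies the fibres of $\mathcal O(d)$ at $0$ and $\infty$, by sending $1$ to $z^d$. In the chosen bases, this is a unit $h_C(\mathcal N)\in B^*$. It is multiplicative in $\mathcal N$, and rescaling $z$ changes it by the $d$-th power of a unit independent of $\mathcal N$. If all degrees are zero, the $h_C(\mathcal N)$ define the *holonomy* $H_1(\Gamma,\mathbb Z)\to B^*$.

Fix a basis $\mathcal G$ of $\operatorname{Pic}(X)\otimes\mathbb Q$ consisting of sufficiently ample line bundles.

**Definition 3.1.** A family $c=(c_G)_{G\in\mathcal G}$ of integral one-cycles on $\Gamma$ is *balanced* if
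$$\sum_Gc_G(C)\,(G\cdot C)=0\quad\text{for every edge }C.\tag{3.1}$$
Its *quantum period* is
$$t_c(\mathcal A)=\prod_{G,\,C}h_C\big(\mathcal A(G)|_{Z_B}\big)^{c_G(C)}\in B^*,$$
where each edge is taken with one orientation.

The period does not depend on the bases, because the $c_G$ are cycles. It does not depend on the coordinates, by (3.1).

### 3.2. Twisting by line bundles

For $G,L\in\operatorname{Pic}(X)$, consider the line bundle
$$\mathcal N(G,L)=\mathcal A(G+L)|_{Z_B}\otimes\mathcal A(G)|_{Z_B}^{-1}\otimes\mathcal A(L)|_{Z_B}^{-1}.$$
Its reduction is trivial, so its holonomy lies in $1+\mathfrak m$.

**Proposition 3.2.** *The holonomy of $\mathcal N(G,L)$ along $\partial Y$ is $q^{\varepsilon\pi_Y(G\cdot L\cdot Y)}$, where $\varepsilon=\pm1$ is a universal sign.*

*Proof.* By Theorem 1.1(d), quasi-coherent sheaves on $\mathcal X$ are graded modules over $\bigoplus_E\mathcal O_X(E)$. This algebra has the flat deformation $\bigoplus_E\iota_*\mathcal A(E)$. The sections $1\in\mathcal A(D_i)$ with $D_i\supset Y$ form a central regular sequence in it. Dividing by them gives a flat deformation $Y_B$ of the orbifold $Y$. We consider complexes of graded modules that are locally perfect.

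By the McKay correspondence [KV, CT], $Y$ is derived equivalent to the minimal resolution of its coarse space. This is a smooth rational surface, so it has a full exceptional collection [Or].

Exceptional objects lift to $Y_B$, since the obstructions lie in $\operatorname{Ext}^2$ [Low]. Derived homomorphisms commute with reduction, and a perfect complex with zero reduction is zero. So the lifts form a full exceptional collection over $B$, and reduction $K_0(Y_B)\to K_0(Y)$ is bijective. Restricting to the boundary cycle and taking determinants now gives a homomorphism
$$K_0(Y)\longrightarrow\operatorname{Pic}\big((\partial Y)_B\big).$$

In $K_0(Y)$ we have $([G]-1)([L]-1)=(G\cdot L\cdot Y)[\mathcal O_p]$. It is therefore enough to treat one pair with intersection number one. Take $G=-D_i$ and $L=-D_j$, where $D_i\cap Y=C^-$ and $D_j\cap Y=C$. These divisors are Cartier near $Y$.

On every component of the cycle other than $C$, the bimodule $\mathcal J_j$ restricts to an ideal of the structure sheaf, so it is untwisted. On $C$ it is twisted by $z\mapsto q^{\pi_Y}z$. Let $\phi$ be the resulting automorphism of the cycle. Then
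$$(\mathcal J_i\mathcal J_j)|_{\partial Y}\simeq\phi^*(\mathcal J_i|_{\partial Y})\otimes\mathcal J_j|_{\partial Y}.$$
Since $\mathcal J_i$ has degree $-1$ on $C$, the holonomy of $\phi^*\mathcal J_i\otimes\mathcal J_i^{-1}$ is $q^{\varepsilon\pi_Y}$. The sign depends only on our conventions. ∎

**Proposition 3.3.** *For each balanced family $c$, there is a linear form $\beta_c$ on $\operatorname{Pic}(U)\otimes\mathbb Q$ such that*
$$t_c(\tau_L\mathcal A)=q^{L\cdot\beta_c}\,t_c(\mathcal A)$$
*for all $q$-deformations $\mathcal A$ and all $L\in\operatorname{Pic}(X)$. The forms $\beta_c$ span the dual of $\operatorname{Pic}(U)\otimes\mathbb Q$.*

*Proof.* The group $1+\mathfrak m$ is uniquely divisible, and the cycles $\partial Y$ span $H_1(\Gamma,\mathbb Q)$. Apply Proposition 3.2 to the deformation of Proposition 2.5. This shows that the formula
$$\lambda_{G,L}(\partial Y)=\varepsilon\pi_Y\,(G\cdot L\cdot Y)$$
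respects the relations among the $\partial Y$. So it defines a class $\lambda_{G,L}\in H^1(\Gamma,\mathbb Q)$. For every $q$-deformation, the holonomy of $\mathcal N(G,L)$ is then $q^{\lambda_{G,L}}$.

The twist $\tau_L\mathcal A$ has the same curve $Z_B$ as $\mathcal A$. Its module deforming $G$ is $\mathcal Hom(\mathcal A(L),\mathcal A(G+L))$, which restricts to $\mathcal A(G)|_{Z_B}\otimes\mathcal N(G,L)$. This gives the formula, with
$$L\cdot\beta_c=\sum_G\lambda_{G,L}(c_G).$$
Twisting by a boundary divisor is trivial, so $\beta_c$ vanishes on the $D_i$.

Suppose that $L\cdot\beta_c=0$ for all balanced $c$. Then the linear form $c\mapsto\sum_G\lambda_{G,L}(c_G)$ on $H_1(\Gamma,\mathbb Q)^{\mathcal G}$ is a linear combination of the left-hand sides of (3.1). Evaluating on the cycles $\partial Y$ gives the hypothesis of Proposition 1.3. Hence $L$ is zero in $\operatorname{Pic}(U)\otimes\mathbb Q$. ∎

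Choose balanced families whose forms $\beta_1,\dots,\beta_\rho$ are integral and form a basis. Let $t=(t_1,\dots,t_\rho)$ be their periods.

### 3.3. Local Torelli theorem and algebraicity

Let $\widehat{\mathbb T}$ be the completion of $(\mathbb C^*)^{1+\rho}$ at the value of $(q,t)$ on the undeformed pair.

**Theorem 3.4.** *The map $(q,t):\mathrm{Def}\to\widehat{\mathbb T}$ is an isomorphism.*

*Proof.* Let $\mathcal H\to\mathrm{Def}$ be a hull. Proposition 2.5 gives a formal arc in $\mathrm{Def}$, with image $(e^\hbar,t(\hbar))$. Its twists are arcs with images
$$\big(e^\hbar,\ e^{\hbar L\cdot\beta_1}t_1(\hbar),\dots,e^{\hbar L\cdot\beta_\rho}t_\rho(\hbar)\big),\qquad L\in\operatorname{Pic}(X).$$
All these arcs lift to $\mathcal H$, and their tangent directions are Zariski dense in $\mathbb P^\rho$.

So $\mathcal H\to\widehat{\mathbb T}$ is surjective on tangent spaces. By Lemma 2.3 it is bijective on tangent spaces, and hence it is a closed immersion. A power series vanishing on all the arcs has zero leading form, so the immersion is an isomorphism. The theorem follows, because $\mathcal H\to\mathrm{Def}$ is surjective. ∎

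**Proof of Theorem 0.1.** We build an algebraic parameter space on which $q$ and $t$ are regular functions. Over a Noetherian local $\mathbb C$-algebra $B$, consider the following data, deforming fixed classical data.

- (a) A graded model with a basis of $\mathcal R_1$, and an element $q$ with $\chi_p=q^\pi$.
- (b) For each $G\in\mathcal G$, a graded right module $\mathcal M_G$ deforming $\bigoplus_{k\ge0}H^0(G+kH)$, free in each degree, with a basis in degree zero.
- (c) For each edge $C$, with $e=H\cdot C$ and $d=G\cdot C$, a unit $\mu$ and graded homomorphisms of algebras and of modules
$$\mathcal R\to\bigoplus_kB[z]_{\le ke},\qquad \mathcal M_G\to\bigoplus_kB[z]_{\le d+ke}.$$

In (c), the product is $f*g=f(z)g(\mu^kz)$ for $f$ in graded degree $k$. We require that $\mathcal I_i$ maps to zero if $D_i\supset C$. We also require that the ideals of the two transverse divisors map to sections vanishing at $0$ and at $\infty$ respectively.

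These data are given by finitely many coefficients. Near the classical point, all conditions are closed: freeness in a given degree is the vanishing of minors, and $\chi_p$ is regular by Lemma 2.4(3). By Noetherianity, the data are represented by the local ring of a scheme $\mathcal P$ of finite type at a closed point.

Over an Artinian ring, Ore localization interprets these data as follows. Item (a) is a $q$-deformation with a basis. Item (b) gives the modules $\mathcal A(G)$, with bases of their sections. Item (c) gives a coordinate on each $C_B$, and identifies the restrictions of $\mathcal A(H)$ and $\mathcal A(G)$ with $\mathcal O(e)$ and $\mathcal O(d)$.

All these choices lift whenever the $q$-deformation lifts. So $\widehat{\mathcal P}\to\mathrm{Def}$ is smooth.

The periods are regular on $\mathcal P$. To see this, take an element of $\mathcal M_G$ of degree zero that vanishes at no vertex, and use it as the basis at every vertex. Then $h_C$ is the ratio of the two extreme coefficients of its image in $B[z]_{\le d}$.

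By Theorem 3.4, the morphism $(q,t):\mathcal P\to(\mathbb C^*)^{1+\rho}$ is smooth at the classical point $y_0$. Choose a connected affine slice $S$ through $y_0$ on which it is étale, and put $\mathbf A=\mathcal R/(s-1)$.

Over the local ring of $y_0$, multiplication by $s$ is a split injection $\mathcal R_k\to\mathcal R_{k+1}$. So $\mathbf A$ is flat there, with fibre $\mathcal O(U)$. The rest of (1) follows from Lemma 2.3. Statement (2) follows from Theorem 3.4, and (3) is Proposition 3.3.

If $\rho=0$, Theorem 3.4 identifies the two graded models in (4) modulo every power of $\hbar$. Since $\mathrm{Def}$ is pro-representable, automorphisms lift [Sc]. So the identifications can be chosen compatibly, which proves (4). ∎

## 4. Roots of unity

The point of this section is that a root of unity of order $\ell$ is $\ell$-adically close to $1$.

### 4.1. Reduction modulo $\ell$

Choose a finitely generated subring $\Lambda\subset\mathbb C$, smooth over $\mathbb Z$, over which $\mathcal X$, $D$, $\sigma$, $S$, $y_0$ and $\mathcal R$ are defined. We use generic freeness and semicontinuity to invert one element of $\Lambda$ so that:

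- Theorem 1.1, Lemma 1.2(4) and the vanishing statements of §2.2 hold in every geometric fibre;
- the exactness used in Lemma 2.4(1) holds in every geometric fibre;
- $(q,t)$ is étale, and the finitely many conditions defining a graded model with $\chi_p=q^\pi$ hold near the section $y_0$.

Let $\ell$ be large and $\Bbbk=\overline{\mathbb F}_\ell$. A sufficiently general lift of a $\Bbbk$-point of $\Lambda$ embeds $\Lambda$ in the Witt ring $W(\Bbbk)$. Let $\zeta$ be a primitive $\ell$-th root of unity, and put
$$O=W(\Bbbk)[\zeta],\qquad\varpi=\zeta-1.$$

By Hensel's lemma, every $t\in O^\rho$ congruent to $t(y_0)$ determines a point $y\in S(O)$ over $(\zeta,t)$ that reduces to $y_0$. The proof of Lemma 2.4 applies over $O$ and its quotients. It gives a graded model $\mathcal R$ over $O$, and a $\varpi$-adically complete, torsion-free sheaf $\mathcal A$ on $X^\circ_\Bbbk$ with $\chi_p=\zeta^\pi$. As in Lemma 2.3, $\varpi^{-1}[-,-]$ reduces to the Poisson bracket of $\sigma$.

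### 4.2. Lifting the Frobenius map

**Proposition 4.1.** *Let $f$ generate $\mathcal O(E)$ on an affine open subset of $X^\circ_\Bbbk$, where $E$ is a boundary divisor. Then $f^\ell$ lifts to a central generator of $\mathcal A(\ell E)$.*

*Proof.* Call a generator $g$ *$j$-central* if conjugation by $g$ is the identity on $\mathcal A/\varpi^j$. Every lift of $f^\ell$ is $2$-central, because $d(f^\ell)=0$. Assume, for some $j\ge2$, that all such $f^\ell$ have $j$-central lifts. Locally, one of $h$ and $1+h$ is a unit. So locally every $\ell$-th power of a regular function has a lift that is central modulo $\varpi^j$.

Let $g$ be a $j$-central lift of $f^\ell$. Conjugation by $g$ is $1+\varpi^j\xi_g$ modulo $\varpi^{j+1}$. It preserves the ideals $\mathcal J_i$ and the commutator, so $\xi_g$ is a logarithmic Poisson vector field. Thus $\iota_{\xi_g}\sigma$ is a closed logarithmic one-form. Set
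$$o(f)=\mathsf C(\iota_{\xi_g}\sigma)\in\mathcal E,$$
where $\mathsf C$ is the logarithmic Cartier operator. Its kernel consists of the exact forms [Ka, Thm 7.2].

*The form $o(f)$ does not depend on $g$.* Two lifts differ by a $j$-central unit $u=1+\varpi^ih$ with $i\ge1$. Conjugation by $u$ is $1+\varpi^{i+1}\{h,-\}$ modulo $\varpi^{i+2}$.

If $i\ge j-1$, the form attached to $u$ is exact. If $i<j-1$, then $dh=0$ modulo $\varpi$, so $h$ reduces to an $\ell$-th power. Let $h'$ be a lift of this power that is central modulo $\varpi^j$. The unit $1+\varpi^ih'$ is $(j+1)$-central. Dividing $u$ by it increases $i$ without changing the form, and we conclude by induction.

*The map $o$ is a tensor.* Multiplying lifts gives $o(ff')=o(f)+o(f')$, and $o$ vanishes on constants. The sum of lifts of $f^\ell$ and $f'^\ell$ lifts $(f+f')^\ell$. Moreover, $\varpi^{-j}[g,-]$ reduces to $f^\ell\xi_g$, and $\mathsf C(f^\ell\alpha)=f\,\mathsf C(\alpha)$. Hence $f\mapsto f\,o(f)$ extends to a derivation $\mathcal O\to\mathcal E$.

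This derivation is logarithmic, since $o(x_i)$ lies in $\mathcal E$. Thus $o(f)=\Phi(d\log f)$ for a global endomorphism $\Phi$ of $\mathcal E$.

*The tensor vanishes.* The value of $\xi_g(x_i)/x_i$ at $p$ is the reduction of
$$\varpi^{-j}\big(\chi_p(\ell m,m_i)-1\big),$$
where $m$ is the exponent of $f$ at $p$. This is zero, because $\zeta^\ell=1$. So $\iota_{\xi_g}\sigma$ vanishes at $p$, and so does its image under $\mathsf C$. Hence $\Phi$ vanishes at $p$, and $\Phi=0$ by Lemma 1.2(4).

Therefore $\iota_{\xi_g}\sigma=dh$ locally. This holds on the whole affine open set, because $d$ is linear over $\ell$-th powers. Multiplying $g$ by $1\pm\varpi^{j-1}h$, with the appropriate sign, makes it $(j+1)$-central. The successive lifts converge to a central one. ∎

**Proof of Theorem 0.2.** Let $\mathcal Z_k\subset\mathcal A(\ell kH)$ be the sheaf of central sections. The reduction of a central section is Poisson central, and hence an $\ell$-th power. By Proposition 4.1, $\mathcal Z_k/\varpi$ is exactly the sheaf of $\ell$-th powers of sections of $\mathcal O(kH)$.

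Since $H^1(X^\circ_\Bbbk,\mathcal O(kH))=0$, the central subalgebra
$$\mathcal C=\bigoplus_kH^0(\mathcal Z_k)\subset\mathcal R$$
is free over $O$, and its reduction is the ring of $\ell$-th powers in $R_\Bbbk$. By Nakayama's lemma, $\mathcal C$ is finitely generated and $\mathcal R$ is finite over it.

Now invert $\varpi$ and set $s=1$. Then $\mathcal R$ becomes $\mathbf A_y$, and $\mathcal C$ becomes its whole centre. In filtration degree $\ell k$, these algebras have dimensions $h^0(\ell kH)$ and $h^0(kH)$. So the rank is $\ell^{2n}$. The algebra $\mathcal R$ remains a domain over every finite extension of $O$, because its reduction is a domain. Hence $\mathbf A_y$ is geometrically a domain.

Finally, choose an embedding $O\hookrightarrow\mathbb C$ over $\Lambda$, so that $y$ becomes a complex point of $S$. As $t$ varies in its residue disc, these points are Zariski dense in at least one component of the divisor $q=\zeta$. There are infinitely many such divisors as $\ell$ varies. ∎

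## 5. Examples: cubic surfaces and varieties without a torus

### 5.1. Cubic surfaces

Let $X$ be a smooth cubic surface and $D$ a triangle of lines, as in [AB, §4.2]. Normalize $\sigma$ so that $\pi_X=1$. The graph $\Gamma$ is a triangle, and $\rho=4$.

A balanced family is a class $\alpha$ in the span of $\mathcal G$ that is orthogonal to the three lines. At $q=1$, the period $t_\alpha$ is the period point of [GHK] evaluated on $\alpha$. Proposition 3.3 reads
$$t_\alpha\longmapsto q^{\varepsilon L\cdot\alpha}\,t_\alpha.$$
This agrees with the five parameters and the shift symmetries of the quantum cubic surfaces of [Ob].

### 5.2. Varieties without a torus

Every finite group $G$ acts freely by affine transformations on some compact torus [AK]. The action extends to a free action on the complexification $T$. Let $G$ act on the dual torus $T^\vee$ through the contragredient of its linear part. Then
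$$U=(T\times T^\vee)/G$$
inherits the canonical symplectic form. The assumptions of §0.2.1 descend along the finite étale quotient.

If $G$ is non-abelian, then so is $\pi_1(U)$. Hence $U$ contains no open torus and is not a cluster variety.

The same holds for $(U'\times T\times T^\vee)/G$, where $U'$ is any variety as in §0.2.1 with a symplectic action of $G$. Theorems 0.1 and 0.2 apply to all these varieties.

## References

- [AB] H. Argüz, P. Bousseau, *Quivers and curves in higher dimension*, arXiv:2308.07270.
- [AK] L. Auslander, M. Kuranishi, *On the holonomy group of locally Euclidean spaces*, Ann. of Math. 65 (1957).
- [BCHM] C. Birkar, P. Cascini, C. Hacon, J. McKernan, *Existence of minimal models for varieties of log general type*, J. Amer. Math. Soc. 23 (2010).
- [BK] R. Bezrukavnikov, D. Kaledin, *Fedosov quantization in positive characteristic*, J. Amer. Math. Soc. 21 (2008).
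- [Bo] P. Bousseau, *Quantum mirrors of log Calabi–Yau surfaces and higher-genus curve counting*, Compos. Math. 156 (2020).
- [BZ] A. Berenstein, A. Zelevinsky, *Quantum cluster algebras*, Adv. Math. 195 (2005).
- [CP] F. Campana, M. Păun, *Orbifold generic semi-positivity: an application to families of canonically polarized manifolds*, Ann. Inst. Fourier 65 (2015).
- [CT] J.-C. Chen, H.-H. Tseng, *A note on derived McKay correspondence*, Math. Res. Lett. 15 (2008).
- [DM] B. Davison, T. Mandel, *Strong positivity for quantum theta bases of quantum cluster algebras*, Invent. Math. 226 (2021).
- [ERT] D. Eisenbud, A. Reeves, B. Totaro, *Initial ideals, Veronese subrings, and rates of algebras*, Adv. Math. 109 (1994).
- [Fe] B. Fedosov, *A simple geometrical construction of deformation quantization*, J. Differential Geom. 40 (1994).
- [FG] V. Fock, A. Goncharov, *Cluster ensembles, quantization and the dilogarithm*, Ann. Sci. Éc. Norm. Supér. 42 (2009).
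- [FKL] C. Frohman, J. Kania-Bartoszynska, T. Lê, *Unicity for representations of the Kauffman bracket skein algebra*, Invent. Math. 215 (2019).
- [GHK] M. Gross, P. Hacking, S. Keel, *Moduli of surfaces with an anti-canonical cycle*, Compos. Math. 151 (2015).
- [GJS] I. Ganev, D. Jordan, P. Safronov, *The quantum Frobenius for character varieties and multiplicative quiver varieties*, arXiv:1901.11450.
- [GKKP] D. Greb, S. Kebekus, S. Kovács, T. Peternell, *Differential forms on log canonical spaces*, Publ. Math. IHÉS 114 (2011).
- [Ha] A. Harder, *Mixed Hodge structures in log symplectic geometry*, arXiv:2005.11367.
- [Ka] N. Katz, *Nilpotent connections and the monodromy theorem*, Publ. Math. IHÉS 39 (1970).
- [KKP] L. Katzarkov, M. Kontsevich, T. Pantev, *Hodge theoretic aspects of mirror symmetry*, arXiv:0806.0107.
- [Ko] M. Kontsevich, *Deformation quantization of algebraic varieties*, Lett. Math. Phys. 56 (2001).
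- [Kol] J. Kollár, *Singularities of the minimal model program*, Cambridge Univ. Press, 2013.
- [KS] M. Kontsevich, Y. Soibelman, *Wall-crossing structures in Donaldson–Thomas invariants, integrable systems and mirror symmetry*, arXiv:1303.3253.
- [KV] M. Kapranov, E. Vasserot, *Kleinian singularities, derived categories and Hall algebras*, Math. Ann. 316 (2000).
- [KX] J. Kollár, C. Xu, *The dual complex of Calabi–Yau pairs*, Invent. Math. 205 (2016).
- [Los] I. Losev, *Deformations of symplectic singularities and orbit method for semisimple Lie algebras*, Selecta Math. 28 (2022).
- [Low] W. Lowen, *Obstruction theory for objects in abelian and derived categories*, Comm. Algebra 33 (2005).
- [LP] A. Lindberg, B. Pym, *Semiclassical Hodge theory for log Poisson manifolds*, arXiv:2408.16685.
- [NT] R. Nest, B. Tsygan, *Deformations of symplectic Lie algebroids, deformations of holomorphic symplectic structures, and index theorems*, Asian J. Math. 5 (2001).
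- [Ob] A. Oblomkov, *Double affine Hecke algebras of rank 1 and affine cubic surfaces*, Int. Math. Res. Not. (2004).
- [Or] D. Orlov, *Projective bundles, monoidal transformations, and derived categories of coherent sheaves*, Izv. Ross. Akad. Nauk Ser. Mat. 56 (1992).
- [PP] A. Polishchuk, L. Positselski, *Quadratic algebras*, Amer. Math. Soc., 2005.
- [PS] C. Peters, J. Steenbrink, *Mixed Hodge structures*, Springer, 2008.
- [Ra] E. Rains, *The birational geometry of noncommutative surfaces*, arXiv:1907.11301.
- [RS] H. Ruddat, B. Siebert, *Period integrals from wall structures via tropical cycles, canonical coordinates in mirror symmetry and analyticity of toric degenerations*, Publ. Math. IHÉS 132 (2020).
- [Sc] M. Schlessinger, *Functors of Artin rings*, Trans. Amer. Math. Soc. 130 (1968).
- [VdB] M. Van den Bergh, *Blowing up of non-commutative smooth surfaces*, Mem. Amer. Math. Soc. 154 (2001).
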